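\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,hyperref}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Nb}{\overline{\mathbb{N}}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\tn}{\widetilde{\mathfrak{n}}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\HH}{\mathrm{HH}}
\DeclareMathOperator{\gr}{gr}
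\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{Generators and slopes in the elliptic Hall category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bezrukavnikov, Losev and Ma computed the trace of the length $0$ object $\varpi^m$ in the affine Hecke category of $\GL_n$ for $m$ coprime to $n$. We compute it for all $m$, and do the same for every simply connected group. For $\GL_n$ we find the Ext algebras of the traces and prove that ordered products of their summands generate the elliptic Hall category. Two conjectures of Gorsky and Negu\c{t} follow. We also show that the subcategory of a given slope does not depend on the slope. It is a deformation of a symmetric power, nontrivial from the third power on.
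\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The positive half of the elliptic Hall category is the sum over $n$ of the categories $\Coh_{\cN,\GL_n\times\C^\times}(\mathfrak C_n)$. Here $\mathfrak C_n$ is the derived scheme of commuting pairs in $\GL_n\times\gl_n$, and the subscript $\cN$ requires the second element to be nilpotent on supports. The product $\star$ is parabolic induction. The trace functor $\widetilde{\CH}$ maps the affine Hecke category of $\GL_n$ to the $n$-th summand, and the traces of the length $0$ objects $\varpi^m$ are the expected generators.

Bezrukavnikov, Losev and Ma \cite[Theorem 4.3, Corollary 4.7]{BLM} proved that for $m$ coprime to $n$ the trace of $\varpi^m$ is the Hodge associated graded of a cuspidal module $\Nb_{m,n}$. They left the other values of $m$ open. They also constructed an action of $S_d$ on the $d$-th power of a cuspidal module and proposed its isotypic components as further generators.

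Throughout the paper we write
\[
n=dr,\qquad m=da,\qquad \gcd(a,r)=1 .
\]
Our first result removes the coprimality assumption: up to an explicit grading shift,
\[
\widetilde{\CH}(\varpi^m)\cong\gr\bigl(\Nb_{a,r}^{\,\star d}\bigr)\qquad\text{for all }m.
\]
This comes from an isomorphism of Hodge modules, valid for all length $0$ elements and all simply connected groups (Theorem \ref{thm:trace}).

We then determine the category that these objects generate. It is best to work with the stack $\cC_n=T^*(\gl_n/\GL_n)$ of commuting matrices $X,Y$, scaled by $\T=(\C^\times)^2$. It contains $\mathfrak C_n/\GL_n$ as the open substack where $X$ is invertible. Let $\cS=\gr(\Nb_{a,r}^{\,\star d})$ on $\cC_n$, and let $\cS_\tau$, $\tau\vdash d$, be its multiplicity spaces for $S_d$. We prove the following.
\begin{itemize}
\item[(i)] $\Ext(\cS,\cS)\cong(\C[x,z]\otimes\Lambda[\xi])^{\otimes d}\rtimes S_d$, where $x,\xi,z$ have cohomological degrees $0,1,2$. For $\widetilde{\CH}(\varpi^m)$ one inverts $x$ (Theorem \ref{thm:ext}, Corollary \ref{coro:group}).
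\item[(ii)] The products $\cS_{\tau_1}\star\dots\star\cS_{\tau_k}$ with strictly increasing slopes $a_i/r_i$, tensored with the characters of $\T$, form a full exceptional collection in $\Coh_{\cN,\T}(\cC_n)$. Their restrictions generate the elliptic Hall category (Theorem \ref{thm:gen}, Corollary \ref{coro:group}).
\item[(iii)] Conjectures 1.2 and 2.2 of Gorsky and Negu\c{t} \cite{GN} hold (Theorem \ref{thm:GN}).
\item[(iv)] The subcategory of $\Coh_\T(\cC_n)$ of slope $a/r$, called the quasi-BPS category, depends only on $d$. For $d\le2$ it is equivalent to the category of matrix factorizations of $0$ on $(\C^3)^d/S_d$. For $d\ge3$ it is a nontrivial deformation of that category (Theorem \ref{thm:slope}).
\end{itemize}
Part (iv) answers the categorical version of a question of P\u{a}durariu and Toda \cite[Section 1.7]{PT1} on a McKay correspondence in dimension three.

The proofs rest on two facts. An object built from Hessenberg matrices corepresents restriction to the Kostant slice, and this restriction kills no cuspidal object. The second fact is a coherent analog of the theorem of Gelfand and Kazhdan that cuspidal representations of $\GL_n$ are generic. Hodge theory is used to express the Hessenberg object through $\cS$.

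\begin{rem}
As in \cite{BLM}, nilpotence is a condition on set-theoretic supports, and we read the conjectures of \cite{GN} in this way. We do not treat the derived structure on the nilpotent locus suggested in \cite[Remark 2.1]{GN}. Statements (i)--(iv) are proved for $\GL_n$ only, and we do not claim that the equivalences in (iv) are monoidal.
\end{rem}

Let us compare this with earlier work. In the trace of the category of affine Soergel bimodules, the counterparts of the isomorphism above and of (i) are due to Gorsky and Negu\c{t} \cite{GN}, who also use ribbon Schur functions. For slope $0$ compare \cite{BCHN}. The existence of the action in \cite[Conjecture 1.2]{GN} was proved in \cite{BLM} for a variant of the objects involved. Characters of the sheaves $\cS_\tau$ were studied by Boixeda Alvarez, Hameister and Ma \cite{BHM}. The new part of (ii) is the description of the components of P\u{a}durariu's semiorthogonal decomposition \cite{Pa}, whose localized $K$-theory was found in \cite{PT1,PT2}. Our weight estimates follow the method of \cite{SV,HL,PT2}. Related work of Cautis, P\u{a}durariu and Toda is announced in \cite{GN}; we have not seen it. The source of the deformation in (iv) is a coherent version of Gunningham's non-split Mackey filtration \cite{Gu}.

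Section \ref{S:prelim} contains the preliminaries, and the traces are computed in Section \ref{S:traces}. Section \ref{S:kostant} deals with the Kostant slice. Statements (i) and (ii) are proved in Section \ref{S:ind}, statement (iii) in Section \ref{S:GN}, and statement (iv) in Section \ref{S:slope}.

\section{Preliminaries}\label{S:prelim}

\subsection{Hodge modules}\label{SS:hodge}
We keep the notation of \cite{BLM}. The functor $\gr$ commutes with smooth pullback and projective pushforward, hence with parabolic induction, and $\gr\circ\CH\cong\widetilde{\CH}\circ\gr$; see \cite[Lemma 2.2, Proposition 2.3, Theorem 2.8, Lemma 5.2]{BLM}. For $\GL_n$ the equivariance is twisted by $\frac mn\tr$, so the center acts on associated graded sheaves with weight $m$.

The module $\Nb_{a,r}$, on $\GL_r$ or on $\gl_r$, is the clean extension of a rank one equivariant local system on the regular matrices with a single eigenvalue. The group $S_d$ acts on $\Nb_{a,r}^{\,\star d}$, generically by deck transformations, with multiplicity spaces $IC(\mathbb E_{a,\tau})$ \cite[Section 6]{BLM}. On $\gl_n$, the Fourier transforms of the $IC(\mathbb E_{a,\tau})$ are all the simple equivariant modules with the given twist and nilpotent support. This is the generalized Springer correspondence, see \cite[Proposition 6.7]{BLM}.

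\subsection{Matrix factorizations}
Except in Section \ref{SS:group}, $G$ is a product of general linear groups and $B$ is its upper triangular subgroup. Let $\alpha_i$ be the simple roots, $\sigma=\sum\alpha_i$, $\n=[\mathfrak b,\mathfrak b]$ and $\tn=\n+\mathfrak z(\g)$. Put
\[
V=V_G=\g^3,\qquad f(X,Y,Z)=\tr Z[X,Y].
\]
The coordinates of $X$ and $Y$ have $\T$-weights $q_1$ and $q_2$. Those of $Z$ have weight $(q_1q_2)^{-1}$ and cohomological degree $2$. A \emph{twist} is a character of $\T$ combined with a cohomological shift. We set $q_3=(q_1q_2)^{-1}[-2]$ and $\Pi=q_1q_2[1]$, so that
\begin{equation}\label{eq:period}
q_1q_2q_3[2]=1,\qquad \Pi=(q_3[1])^{-1}.
\end{equation}

Let $\sM_G$ be the category of $G\times\T$-equivariant graded matrix factorizations of $f$. Equivalently, its objects are two-periodic factorizations equivariant for the separate scalings of $X,Y,Z$. In particular, we may permute the three matrices cyclically. Every object has a minimal model $F=\C[V]\otimes F_0$, where $F_0$ is the cohomology of the fiber at $0$. The support of $F$ is closed, stable under $G$ and the scalings, and consists of commuting triples.

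We write $\Ext(F,F')$ for the cohomology of $(F^\vee\otimes F')^G$. It is finitely generated over $\C[V]^G$ and graded by cohomological degree and $\T$-weight. \emph{Degree $0$} refers to both gradings. The cone of an invariant function $g$ on $F$ is denoted by $F/g$. The functions $x,y,z$ are the averages of the eigenvalues of $X,Y,Z$; for a Levi subgroup, $x_i,y_i,z_i$ are the averages over the $i$-th block.

Koszul duality $\mathcal F\mapsto\mathcal F\otimes\C[Z]$ identifies $\Coh_\T(T^*(\g/G))$ with $\sM_G$, see \cite{Is,Hi,PT1}. We use this identification silently. Suppose that $E_1\subset\g^2$ and $E_2\subset\g$ are $B$-stable subspaces and that the commutator maps $E_1$ to $E_2$. Take a character $\chi$ as a line bundle on the derived zero locus of this map, modulo $B$. By the Koszul resolution, its direct image corresponds to that of
\begin{equation}\label{eq:koszul}
\chi\otimes\det E_2^*\otimes\Pi^{\dim E_2}\quad\text{from}\quad(E_1\times E_2^\perp)/B.
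\end{equation}
For a standard parabolic $P$ with Levi subgroup $L$, consider $V_L/L\xleftarrow{q}\p^3/P\xrightarrow{p}V/G$ and set
\[
\Ind_L^G(A)=p_*(q^*A\otimes\det\n_P^{-1}).
\]
In the same way, the product $\star$ corresponds to $\Pi^{\dim\n_P}\Ind_L^G$. By \eqref{eq:period}, the relative dualizing complex of $p$ is $\det\n_P^{-2}$, with no twist.

\subsection{Quasi-BPS categories}
Let $\delta$ be a $W$-invariant rational weight with integer sum on each factor of $G$. For a cocharacter $\mu$ put $\eta(\mu)=\sum_{\beta>0}|\la\mu,\beta\ra|$, the sum being over the positive roots. The \emph{quasi-BPS category} $\sW_{G,\delta}\subset\sM_G$ consists of all $F$ such that the weights $\gamma$ of $F_0$ satisfy
\[
\la\mu,\gamma-\delta\ra\le\eta(\mu)\quad\text{for all }\mu.
\]
Thus the weights lie in the polytope $\delta+\operatorname{conv}(W\cdot2\rho)$. We call $F$ \emph{cuspidal} if they lie in its relative interior. For $G=\GL_n$ and $\delta=(m/n,\dots,m/n)$ we write $\sW_{m,n}$. If $d=1$, the facets contain no integral weights, so all objects are cuspidal.

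\begin{thm}[{\cite[Theorem 1.1]{Pa}, see also \cite{PT1,PT2}}]\label{thm:SOD}
Let $L=\prod\GL_{n_i}$ run over the standard Levi subgroups of $\GL_n$, and $\delta=(m_i/n_i)_i$ over the strictly increasing sequences of slopes. The functors $\Ind:\sW_{L,\delta}\to\sM_{\GL_n}$ are fully faithful, and their images form a semiorthogonal decomposition.
\end{thm}

The duality $F\mapsto F^\vee$ commutes with $\Ind$ and negates slopes. So the theorem holds for decreasing sequences too, and conventions on the order do not matter.

\subsection{Restriction}
Let $\mu$ be a dominant cocharacter with centralizer $L$ and parabolic $P$. For $F\in\sW_{G,\delta}$, let $\Res_LF$ be the part of $F|_{V_L}\otimes\det\n_P^{-1}$ of $\mu$-weight $\la\mu,\delta\ra$. This is the largest weight allowed. The fiber of $\Res_LF$ at $0$ records the weights of $F_0$ on one face of the polytope, so $\Res_LF\in\sW_{L,\delta}$. Taking a smallest face that contains a weight, we see that every $F\neq0$ has a nonzero cuspidal restriction, possibly with $L=G$.

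\begin{lem}\label{lem:adj}
For $A\in\sW_{L,\delta}$ and $F\in\sW_{G,\delta}$ we have $\Ext(\Ind_L^GA,F)=\Ext(A,\Res_LF)$.
\end{lem}
\begin{proof}
By duality for $p$, the left hand side is the cohomology of
\[
\bigl(\Lambda\n_P^*\otimes\C[\n_P^3]\otimes\C[V_L]\otimes A_0^*\otimes F_0\otimes\det\n_P^{-1}\bigr)^L.
\]
The $\mu$-weights of $\n_P^*$ are negative, and those of $A_0^*\otimes F_0\otimes\det\n_P^{-1}$ are nonpositive. The part of weight $0$ computes the right hand side.
\end{proof}

Let $Q$ be a standard parabolic and $E\subset V$ a graded $Q\times\T$-stable subspace. Let $N=\cO_E\otimes N_0$ be a $Q$-equivariant factorization of $f|_E$, and $F$ its direct image under $E/Q\to V/G$. For $w\in W$ put
\[
I_w=\bigl((V/wE)^*\bigr)^{\mu>0},\qquad J_w=(\g/w\mathfrak q)^{\mu<0}.
\]

\begin{lem}\label{lem:loc}
$F|_{V_L}$ has a filtration, functorial in $N$, with quotients indexed by $W_L\backslash W/W_Q$. The $\mu$-weights of the quotient for $w$ are at most
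\[
b_w=\max{}_\mu(wN_0)+\la\mu,\det I_w\otimes\det J_w\ra,
\]
where $\max_\mu$ is the largest $\mu$-weight. Its part of weight $b_w$ is the direct image from $(wE\cap V_L)/(wQ\cap L)$ of the top weight part of $wN$, tensored with $\det I_w\otimes\det J_w[\dim I_w-\dim J_w]$.
\end{lem}
\begin{proof}
Push $N$ forward to $G/Q\times V$ and restrict to $G/Q\times V_L$. This gives a factorization $\mathcal K$ with $F|_{V_L}=R\Gamma(G/Q,\mathcal K)$. Filter by local cohomology along the $P$-orbits, as in \cite{HL}. The orbit of $w$ is attracted by $\mu$ to $LwQ/Q$. Functions along the attracting directions have negative weights, and so does the normal space $J_w$. Hence the top weight part of the local cohomology is the cohomology over $LwQ/Q$ of the top weight part of $\mathcal K\otimes\det J_w[-\dim J_w]$.

By the Koszul resolution, the fiber of $\mathcal K$ at $w$ is filtered by the objects $wN|_{wE\cap V_L}\otimes\Lambda^j\bigl(((V/wE)^*)^{\mu\ne0}\bigr)[j]$. The top weight occurs only in the term containing $\det I_w$.
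\end{proof}

\begin{lem}\label{lem:mackey}
The functor $\Ind$ maps $\sW_{M,\delta}$ to $\sW_{G,\delta}$ for every standard Levi subgroup $M$. If $G=\GL_n$, $L=\GL_r^d$ and $\delta=m/n$, then $\Res_L\Ind_L^GA$ has a functorial filtration with quotients $wA$, $w\in S_d$, with no twists.
\end{lem}
\begin{proof}
Apply Lemma \ref{lem:loc} to the parabolic $Q$ of $M$ and $E=\mathfrak q^3$. Put $\nu=w^{-1}\mu$ and $t_+=\max(t,0)$. A root $\beta$ of $\n_Q$ with $\la\nu,\beta\ra=t$ contributes $-t+3t_+-t_+=|t|$ to $b_w$. So
\[
b_w=\max{}_\nu(A_0)+\sum_{\beta\in\n_Q}|\la\nu,\beta\ra|\le\la\mu,\delta\ra+\eta(\mu).
\]
This proves the first claim. In the second, $M=L$ and $A$ is cuspidal. Equality therefore requires $\nu$ to be central in $L$, that is, $w$ must normalize $L$. For such $w$ put $I=\n_P\cap w\n_P$. The contribution is $wA$ tensored with $\det(w\n_P)^{-1}\otimes\det I^{2}=\det\n_P$ and with $(q_1q_2q_3[2])^{\dim I}=1$.
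\end{proof}

\section{Traces of length $0$ elements}\label{S:traces}

\subsection{Simply connected groups}\label{SS:group}
In this subsection $G$ is semisimple and simply connected. Let $\lambda$ be a rational weight and $\theta=e^{2\pi i\lambda}$. We call $\theta$ \emph{regular} if $\theta(\beta^\vee)\ne1$ for all roots $\beta$. For a Levi subgroup $L$, let $O_L$ be the set of regular elements of $L$ with central semisimple part.

\begin{thm}\label{thm:trace}
Let $\theta$ be regular and $w\in W_\theta$. Then $w$ is conjugate to a Coxeter element $c$ of a standard Levi subgroup $L$ with $[L,L]=\prod_j\SL_{r_j}$, and there is an isomorphism of Hodge modules
\[
\CH(\nabla_{w,\theta})\cong\Ind_L^G(\mathbb N_L)\Bigl(-\frac{\ell(w)+\ell(c)}2\Bigr).
\]
Here $\mathbb N_L$ is the clean extension of an equivariant rank one local system of type $(0,0)$ on $O_L$, on which the center of each $\SL_{r_j}$ acts faithfully.
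\end{thm}
\begin{proof}
{\it Step 1.} We use the standard objects $\Delta_v$ with monodromies in $W\theta$ and their convolution, as in \cite[Section 2]{Lu1} and \cite{LY}. By regularity, the monodromy around every Bott--Samelson divisor is nontrivial, so $\Delta_v=\nabla_v$. We have $\Delta_v*\Delta_{v'}=\Delta_{vv'}$ when lengths add. For a simple reflection $s$ we have $\Delta_s*\Delta_s=\Delta_1(-1)$: the convolution fiber over $1$ is an affine line, and the fiber over $s$ is $\C^\times$ with a nontrivial local system. Hence
\[
\Delta_v*\Delta_{v'}\cong\Delta_{vv'}\bigl(-\tfrac12(\ell(v)+\ell(v')-\ell(vv'))\bigr)\quad\text{for all }v,v'.
\]
Rotating a chain of Borel subgroups gives $\CH(A*A')\cong\CH(A'*A)$. Apply this to $A=\Delta_v$ and $A'=\Delta_w*\Delta_{v^{-1}}$. For $w'=vwv^{-1}$ we get
\begin{equation}\label{eq:conj}
\CH(\Delta_{w,\theta})\cong\CH(\Delta_{w',v\theta})\bigl(-\tfrac12(\ell(w)-\ell(w'))\bigr).
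\end{equation}

{\it Step 2.} Conjugate $(w,\lambda)$ so that $w$ is elliptic in the Weyl group of a standard Levi subgroup $L$. Let $\lambda'$ be the restriction of $\lambda$ to the maximal torus of $L'=[L,L]$. It is interior to an alcove, by regularity. The element $t_{\lambda'-w\lambda'}w$ of the extended affine Weyl group of $L'$ fixes $\lambda'$, so it preserves this alcove. It has no other fixed point, so it is transitive on the vertices of each simplex factor. This happens only in type $A$, for a generator of the group of length $0$ elements.

Thus $L'=\prod\SL_{r_j}$, the element $w$ is an $r_j$-cycle in each factor, and $\lambda'-w\lambda'$ is faithful on the center of each factor. Conjugating once more, we may assume that $w$ is the Coxeter element $c$ whose Bruhat cell consists, in each factor, of the Hessenberg matrices with nonzero subdiagonal.

{\it Step 3.} Now $\CH_G(\Delta_c)=\Ind_L^G\CH_L(\Delta_c)$ and $\CH_L(\Delta_c)=\kappa_!\F$. The source of $\kappa$ consists of an element $g\in L$ together with a cyclic line for $g$ in each $\C^{r_j}$. The center of $L'$ acts on the rank one local system $\F$ by $\lambda'-w\lambda'$.

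The image of $\kappa$ is the regular locus. The fiber over $g$ is a torsor for the connected commutative group $Z_{L'}(g)/Z(L')$, and $\F$ restricts to the local system given by the central character. If $g$ has two distinct eigenvalues in the $j$-th factor, then its centralizer in $\SL_{r_j}$ has fewer than $r_j$ components. The local system is then nontrivial and has no compactly supported cohomology. Over $O_L$, the map $\kappa$ is a bundle of affine spaces of dimension $\ell(c)$, and $\F$ descends to a local system $\mathbb K$. So $\kappa_!\F=j_!\mathbb K(-\ell(c))$, where $j:O_L\hookrightarrow L$. This object is pure because $\Delta_c$ is clean, so $\mathbb K$ is clean as well. Combining this with \eqref{eq:conj} proves the theorem.
\end{proof}

Take $\lambda=\rho/h$ on each simple factor, where $h$ is the Coxeter number. Then $0<\la\lambda,\beta^\vee\ra<1$ for $\beta>0$, and every length $0$ element $\omega=t_\nu w$ fixes $\lambda$. By \cite[Corollary 3.6]{BLM}, $\gr\nabla_{w,\theta}$ is a line bundle on the subscheme $\Lambda_w$ of the Steinberg variety. As in \cite[Section 4]{BLM}, we take it as the object $\omega$ of the affine Hecke category. So Theorem \ref{thm:trace} gives, for every $\omega$,
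\[
\widetilde{\CH}(\omega)\cong\gr\Bigl(\Ind_L^G(\mathbb N_L)\bigl(-\tfrac12(\ell(w)+\ell(c))\bigr)\Bigr).
\]

\subsection{The $\GL_n$ lift}
The lift in \cite[Section 4.3]{BLM} takes the exterior product with $\cO_{\C^\times}$ and descends along $\SL_n\times\C^\times\to\GL_n$. It makes sense for all $m$, and it defines $\varpi^m$.

\begin{coro}\label{coro:GL}
Let $m_0\in\{0,\dots,n-1\}$ be the residue of $m$, and $e=\frac12(m_0(n-m_0)+n-d)$. Then $\widetilde{\CH}(\varpi^m)\cong\gr\bigl(\Nb_{a,r}^{\,\star d}(-e)\bigr)$.
\end{coro}
\begin{proof}
Here $w$ is the $m_0$-th power of the long cycle. It has length $m_0(n-m_0)$ and $d$ cycles of length $r$, so $\ell(c)=n-d$. The lift of $\mathbb N_L$ is the clean extension of a rank one local system on $O_{\GL_r^d}$. The twist $m/n$ forces its central character on each $\SL_r$ to be $a$. Hence the lift is $\Nb_{a,r}^{\boxtimes d}\otimes\mathcal L$, where $\mathcal L$ is a local system of finite order pulled back along the determinants. The equivariant line bundle underlying $\mathcal L$ and its Hodge filtration are trivial, so $\mathcal L$ does not affect $\gr$. Finally, $\gr$ commutes with induction.
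\end{proof}

The same argument with $\mathcal L$ shows that $\gr\Nb_{a,r}$ for $\GL_r$ is the restriction of $\gr\Nb_{a,r}$ for $\gl_r$. From now on we work with Lie algebras.

\subsection{Lie algebra case}
Let $H=\mathfrak b+\sum\g_{-\alpha_i}$ be the Hessenberg space. Let $u_i$ be the subdiagonal entries, and $H^\circ\subset H$ the locus where they are all nonzero. Define a character $\chi$ by
\[
\chi-\delta=\sum c_i\alpha_i,\qquad 0<c_i\le1.
\]
The function $f$ vanishes on $E=H\times\tn\times\tn$. The \emph{Coxeter object} $\cE_G\in\sM_G$ is the direct image of the line bundle $\chi-2\rho$ from $E/B$. For $G=\GL_n$ we denote it by $\cE_{m,n}$.

Let $\F$ be the twisted equivariant local system on $H^\circ$ generated by $\prod u_i^{c_i-1}$. Let $K_{m,n}$ be its $!$-direct image under $H^\circ/B\to\gl_n/\GL_n$. For $d=1$, the following proposition is close to \cite[Proposition 3.8]{Ma}.

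\begin{prop}\label{prop:hodge}
After forgetting the $\T$-equivariance:
\begin{enumerate}
\item $\gr K_{m,n}$ is a shift of $\cE_{m,n}/y$;
\item $K_{a,r}\cong\Nb_{a,r}(1-r)$;
\item $\gr K_{m,n}$ is an iterated cone of shifts of summands of $\gr(\Nb_{a,r}^{\,\star d})$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) The exponents $c_i-1$ lie in $(-1,0]$. So our section generates the Hodge filtration on the $!$-extension of $\F$ to $H$, as in the proof of \cite[Theorem 3.4]{BLM}. The associated graded is the line bundle $\chi-\sigma$ on the scheme of covectors $u^*\in\n/[\n,\n]\subset H^*$ with $u_iu_i^*=0$ for all $i$.

Now use the formula for projective pushforward. On pairs $(X,Y)$ our equations say that $Y\in\n$ and that the diagonal of $[X,Y]$ vanishes. The moment map supplies the entries above the diagonal. The relative canonical bundle is $\sigma$. So $\gr K_{m,n}$ is the direct image of $\chi$ from the derived zero locus of the commutator $H\times\n\to\mathfrak b\cap\mathfrak{sl}_n$. It remains to apply \eqref{eq:koszul}.

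(2) No $c_i$ is an integer, so the extension of $\F$ to $H$ is clean. Step 3 in the proof of Theorem \ref{thm:trace} applies without change.

(3) The complex $K_{m,n}$ is monodromic for dilations, and by (1) its singular support is nilpotent. So the Fourier transform of each simple constituent has nilpotent support. By Section \ref{SS:hodge}, the constituent is some $IC(\mathbb E_{a,\tau})$ as a $D$-module. The Hodge structure on a simple $D$-module is unique up to a one-dimensional factor, and this factor only shifts the filtration.
\end{proof}

\section{Restriction to the Kostant slice}\label{S:kostant}

Let $\mathfrak c\subset H^\circ$ be the space of companion matrices in each factor of $G$.

\begin{thm}\label{thm:whit}
The object $\cE_G$ lies in $\sW_{G,\delta}$, and the following hold.
\begin{enumerate}
\item For $F\in\sW_{G,\delta}$ we have $\Ext(\cE_G,F)\cong H^*(F|_{\mathfrak c\times\tn\times\tn})$.
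\item If $F$ is nonzero and cuspidal, this space is nonzero.
\item $\Ext(\cE_{a,r},\cE_{a,r})=\C[x,y,z]$.
\end{enumerate}
\end{thm}

We first compute the restrictions of the Coxeter object.

\begin{lem}\label{lem:rescox}
We have $\cE_G\in\sW_{G,\delta}$. If $L\subset\GL_n$ has $k$ blocks, of sizes divisible by $r$, then
\[
\Res_L\cE_{m,n}\cong(q_1[1])^{1-k}\otimes\cE_L/(y_i-y_{i+1},\,z_i-z_{i+1})_{1\le i<k}.
\]
\end{lem}
\begin{proof}
The nonzero weights of $(V/E)^*$ are the positive roots, each taken three times, except that simple roots are taken twice. With $\nu=w^{-1}\mu$, Lemma \ref{lem:loc} gives
\[
b_w=\la\mu,\delta\ra+\eta(\mu)+\sum_i\bigl(c_i\la\nu,\alpha_i\ra-\la\nu,\alpha_i\ra_+\bigr).
\]
The last sum is nonpositive, which proves the first claim. Since $c_i>0$, it can vanish only for dominant $\nu$, that is, for $w=1$. For $L$ as in the statement it does vanish, because $c_i=1$ for the $k-1$ simple roots outside $L$.

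The space $I_1$ is $\n_P\otimes(q_1+q_2+q_3)$ with these $k-1$ roots removed from the first summand, and $J_1=\n_P^*$. By \eqref{eq:period} the resulting twist is $(q_1[1])^{1-k}$. The character $\chi$ minus these roots is the character defining $\cE_L$. Finally, $E\cap V_L$ is cut out in the corresponding space for $L$ by the stated equations.
\end{proof}

\begin{lem}\label{lem:generic}
The support of a nonzero cuspidal object $F$ contains a point $(X,0,0)$ with $X$ regular.
\end{lem}
\begin{proof}
If $(X,Y,Z)$ lies in the support, then so does $(X,0,0)$. Choose such a point $(X_0,0,0)$ for which the sum of the degrees of the minimal polynomials, over the factors of $G$, is maximal. Suppose that in a factor $\GL_n$ this degree is $k<n$. We work in that factor and keep the others fixed.

After conjugation, $X_0=C\oplus X'$ on $\C^k\oplus\C^{n-k}$. Here $C$ is the companion matrix of the minimal polynomial, so $Ce_i=e_{i+1}$ for $i<k$. Let $\mu$ scale $\C^k$. Consider the affine space $S$ of triples
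\[
X=\begin{pmatrix}C&e_1b\\ c\,e_k^*&X'\end{pmatrix},\qquad Y,Z\in\operatorname{Hom}\bigl(\C^{n-k},\operatorname{span}(e_1,\dots,e_{k-1})\bigr),
\]
where $b$ is a row and $c$ is a column of size $n-k$. The cocharacter $\mu$ acts on $S$ with weights $\pm1$, and
\[
\dim S=2(n-k)+2(k-1)(n-k)=2\eta(\mu).
\]
Since $[Y,Z]=0$ on $S$, the restriction $F|_S$ is a two-periodic complex.

We claim that the support meets $S$ only at $(X_0,0,0)$. If $c\ne0$, then $e_1,Xe_1,\dots,X^ke_1$ are linearly independent. If $b\ne0$, then $e_k^*,e_k^*X,\dots,e_k^*X^k$ are linearly independent. Both cases contradict maximality, so $X=X_0$ on the support. Then $CY=YX'$. Together with $e_k^*Y=0$, this gives $e_{k-1}^*Y=0,\dots,e_1^*Y=0$ in turn. The same applies to $Z$, and the claim follows.

Thus $M=H^*(F|_S)$ is nonzero and finite dimensional. The Koszul resolution gives a spectral sequence from $M\otimes\Lambda S^*$ to the cohomology of the fiber of $F$ at $(X_0,0,0)$. The part of highest $\mu$-weight lies in a single exterior degree, so it survives. So does the part of lowest weight. These two weights differ by at least $\dim S=2\eta(\mu)$. But both occur in $F_0$, whose weights lie in an open interval of length $2\eta(\mu)$ by cuspidality. This is a contradiction.
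\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:whit}]
(1) For a character $\nu=\delta+\sum\nu_i\alpha_i$ put $\Gamma_\nu=R\Gamma(E/B,F\otimes\C_{-\nu-2\rho})$. The relative canonical bundle of $E/B\to V/G$ is $\sigma-4\rho$. So, up to a twist, $\Ext(\cE_G,F)$ is the cohomology of $\Gamma_{\chi-\sigma}$. For $\nu=\chi-\sigma$ all $\nu_i$ exceed $-1$.

The cone of $u_i:\Gamma_\nu\to\Gamma_{\nu+\alpha_i}$ is the cohomology of $F\otimes\C_{-\nu-\alpha_i-2\rho}$ on $\{u_i=0\}/B$. Let $\mu$ be the $i$-th fundamental coweight. The $\mu$-weights of $\n^*$, and of functions on $\{u_i=0\}$, are nonpositive. Those of $F_0\otimes\C_{-\nu-\alpha_i-2\rho}$ are at most $-\nu_i-1$. So the cone vanishes whenever $\nu_i>-1$. Passing to the colimit, we may replace $H$ by $H^\circ$. Finally, $H^\circ\cong B/Z(G)\times\mathfrak c$, and $Z(G)$ acts trivially on our complex.

(2) By Lemma \ref{lem:generic}, $F$ has a nonzero fiber at a point of $\mathfrak c\times0\times0$. An acyclic two-periodic complex of vector bundles on an affine space is contractible, so $F|_{\mathfrak c\times\tn\times\tn}$ is not acyclic.

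(3) Splitting off the scalar matrices gives $\cE_{a,r}=\cE^0\boxtimes\cO_{\C^3}$. The preceding arguments apply equally to traceless matrices. So it suffices to show that the restriction of $\cE^0$ to $(\mathfrak c\cap\mathfrak{sl}_r)\times\n\times\n$ has one-dimensional cohomology.

By Proposition \ref{prop:hodge}, $\cE^0$ is a shift of the associated graded of the cuspidal module on $\mathfrak{sl}_r$. Where $X$ is regular, this is a line bundle on the conormal bundle to the regular nilpotent orbit. The orbit meets the slice transversally at the nilpotent companion matrix $e$. We are reduced to the factorization of $\tr Z[e,Y]$ given by the structure sheaf of $\{[e,Y]=0\}$. Let $O$ be the quotient of $\mathfrak{sl}_r$ by the centralizer of $e$, with the Kirillov form $\Omega$. Our factorization is $\Lambda O^*$, with differential the sum of contraction with $Y$ and multiplication by $\Omega(\cdot,Z)$. The space $\n$ embeds in $O$ as a Lagrangian. So on $\n\times\n$ we get the Koszul complex of a system of linear coordinates, and its cohomology is one-dimensional.
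\end{proof}

\section{Parabolic induction and generation}\label{S:ind}

Put $\cE=\cE_{a,r}$ and
\[
\cP=\cE^{\star d},\qquad \cS=(\cE/y)^{\star d},\qquad R=\C[x_i,y_i,z_i]_{1\le i\le d},\qquad \sA=R\rtimes S_d.
\]
By Proposition \ref{prop:hodge}, $\cS$ is $\gr(\Nb_{a,r}^{\,\star d})$ up to a shift. Both $\cP$ and $\cS$ lie in $\sW_{m,n}$. By Theorem \ref{thm:whit}(3), $\Ext(\cE/y,\cE/y)=\C[x,z]\otimes\Lambda[\xi]$, where $\xi$ has cohomological degree $1$ and weight $q_2^{-1}$.

\subsection{Symmetric group actions}

\begin{thm}\label{thm:ext}
We have $\Ext(\cP,\cP)=\sA$ and $\Ext(\cS,\cS)=(\C[x,z]\otimes\Lambda[\xi])^{\otimes d}\rtimes S_d$, with $S_d$ in degree $0$. The actions of the symmetric groups are compatible with $\star$. The action on $\cS$ is that of \cite{BLM}, up to the sign character.
\end{thm}
\begin{proof}
Let $\mathcal U$ be $\cE$ or $\cE/y$. Put $\Gamma=\Ext(\mathcal U,\mathcal U)^{\otimes d}$ and $\Gamma'=\Ext(\mathcal U^{\star d},\mathcal U^{\star d})$. By Lemmas \ref{lem:adj} and \ref{lem:mackey}, there is a spectral sequence of $\Gamma$-bimodules converging to $\Gamma'$, with terms $\Gamma w$ for $w\in S_d$. As bimodules over $\C[x_1,\dots,x_d]$, these terms are torsion free sheaves on distinct graphs. So the differentials vanish. Hence $\Gamma'$ is free over $\C[x_1,\dots,x_d]$, and it has the Hilbert series of $\Gamma\rtimes S_d$.

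Let $\Delta=\prod_{i<j}(x_i-x_j)$ and $L=\GL_r^d$. Let $\mathfrak l^\circ\subset\mathfrak l$ and $\p^\circ\subset\p$ be the loci where the blocks have disjoint spectra. Then $\p^\circ/P\cong\mathfrak l^\circ/L$ is \'etale over $\gl_n/\GL_n$. On the support of $\mathcal U$ the matrix $X$ has one eigenvalue. So where the $x_i$ are distinct, $\mathcal U^{\star d}$ is the direct image of $\mathcal U^{\boxtimes d}$ under an \'etale map of cotangent stacks. Along the supports this map is an $S_d$-Galois cover. Permuting the factors of $\mathcal U^{\boxtimes d}$, we obtain
\begin{equation}\label{eq:generic}
\Gamma'\subset\Gamma'[\Delta^{-2}]=\Gamma[\Delta^{-1}]\rtimes S_d.
\end{equation}
In view of the Hilbert series, it suffices to show that $S_d\subset\Gamma'$. By transitivity of induction we may assume that $d=2$.

Let $s$ be the transposition. Over $\C[x_1,x_2,z_1,z_2]$, the graphs of $1$ and $s$ meet in codimension $2$ in each of them. So $\Ext^1$ between the two bimodules vanishes. Therefore $\Gamma'=\Gamma\oplus\Gamma e$, where $e$ has degree $0$ and is supported on the graph of $s$. By \eqref{eq:generic}, $e=us$ for a unit $u\in\Gamma[\Delta^{-1}]$ of degree $0$. Such a unit lies in $\C[x_1,x_2,\Delta^{-1}]$, so it is a constant. Thus $s\in\Gamma'$.

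The remaining claims can be checked after inverting $\Delta$. There, all the actions in question permute the factors, up to scalars.
\end{proof}

Let $V_\tau$ be the irreducible representations of $S_d$, and $\cP_\tau$, $\cS_\tau$ the multiplicity spaces in $\cP$, $\cS$. Up to a shift, and up to transposing all partitions, $\cS_\tau=\gr IC(\mathbb E_{a,\tau})$.

\subsection{Generation}

\begin{thm}\label{thm:gen}
\begin{enumerate}
\item Every object of $\sW_{m,n}$ is an iterated cone of twists of the objects $\cP_\tau$. The same holds for $\sW_{G,\delta}$ and the exterior products of these objects.
\item The objects $\cS_{\tau_1}\star\dots\star\cS_{\tau_k}$ of total rank $n$ with strictly increasing slopes, tensored with all characters of $\T$, form an exceptional collection. Every object of $\Coh_{\cN,\T}(\cC_n)$ is an iterated cone of their shifts.
\end{enumerate}
\end{thm}
\begin{proof}
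In this proof $\cP$ and $\cS$ denote the exterior products over the factors of $G$.

(1) We first show that $\Ext(\cP,F)\neq0$ for $0\ne F\in\sW_{G,\delta}$. Choose $M$ such that $\Res_MF$ is nonzero and cuspidal. By Theorem \ref{thm:whit}(2), $\Ext(\cE_M,\Res_MF)\ne0$. By the graded Nakayama lemma, this remains true for the quotient $\cE_M'$ of $\cE_M$ by all the $y_i$. So $\Ext(\Ind_M^G\cE'_M,F)\ne0$ by Lemma \ref{lem:adj}. Forget the $\T$-equivariance, which does not change $\Ext$. By Proposition \ref{prop:hodge}, $\Ind_M^G\cE_M'$ lies in the thick subcategory generated by $\cS$, hence in the one generated by $\cP$. The claim follows.

The module $\Ext(\cP,F)$ is finitely generated over $\Ext(\cP,\cP)$, by Lemma \ref{lem:adj} and Theorem \ref{thm:whit}(3). This algebra has finite global dimension by Theorem \ref{thm:ext}. Choose a sum of twists of $\cP$ with a map to $F$ that is surjective on $\Ext(\cP,-)$, and replace $F$ by the fiber of this map. After finitely many steps the module becomes projective. At that point there is a map to $F$, from a sum of twists of summands of $\cP$, that is bijective on $\Ext(\cP,-)$. Its cone vanishes by the previous paragraph.

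(2) An object has nilpotent support exactly when all $\tr Y^j$ act nilpotently on it. The functors in Theorem \ref{thm:SOD} are linear over the invariant functions. So the decomposition restricts to such objects, and we may assume that $F\in\sW_{G,\delta}$.

If some functions act by zero on an object, then the object is a summand of its quotient by them. Thus $F$ is a summand of its quotient by high powers of the $\tr Y^j$. By (1), $F$ lies in the thick subcategory generated by the twists of the same quotient of $\cP$. That quotient is induced from an iterated cone $A$ of twists of an exterior product of objects $\cE$, and the $y_i$ act nilpotently on $A$. Now apply the same observation to $A$ and the $y_i$. It shows that $F$ lies in the thick subcategory generated by the twists of $\cS$.

Grade the characters of $\T$ by $q_1\mapsto1$, $q_2\mapsto-2$. Then $x,z,\xi$ all have positive weight. By Theorem \ref{thm:ext}, the indecomposable summands of $\cS$, tensored with characters, form an exceptional collection when ordered by this grading. The triangulated subcategory generated by an exceptional collection is thick, so no summands need to be taken.
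\end{proof}

\begin{coro}\label{coro:group}
On $\mathfrak C_n$, the Ext algebra of $\widetilde{\CH}(\varpi^m)$, summed over the grading shifts, is
\[
(\C[x^{\pm1},z]\otimes\Lambda[\xi])^{\otimes d}\rtimes S_d.
\]
The sheaves $\gr IC(\mathbb E_{a,\tau})$ are indecomposable and pairwise nonisomorphic. Their products with strictly increasing slopes, with all grading shifts, generate $\Coh_{\cN,\GL_n\times\C^\times}(\mathfrak C_n)$ as a thick subcategory.
\end{coro}
\begin{proof}
The first claim follows from Corollary \ref{coro:GL} and Theorem \ref{thm:ext} by inverting $\det X$. In cohomological degree $0$, our sheaves correspond to the $S_d$-equivariant vector bundles $\cO\otimes V_\tau$ on $(\C^\times)^d$. Their fibers at the identity are irreducible and distinct, which proves the second claim.

The morphism $\mathfrak C_n/(\GL_n\times\C^\times)\to\cC_n/\T$ is smooth and affine. Its direct image on ind-coherent sheaves is therefore conservative. So pullbacks generate, and the last claim follows from Theorem \ref{thm:gen}(2).
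\end{proof}

\section{The conjectures of Gorsky and Negu\c{t}}\label{S:GN}

We recall the objects of \cite[Section 2]{GN}. The object $\cH_{m,n}$ is the direct image of the line bundle $\chi-\sigma$ from the derived zero locus of the commutator $\tn\times\n\to[\n,\n]$. The coordinates of $\chi-\sigma$ are $\lfloor mi/n\rfloor-\lfloor m(i-1)/n\rfloor$. The object $\cH'_{a,r}$ is the direct image described in the proof of Proposition \ref{prop:hodge}(1).

The $K$-theory embeds into a shuffle algebra with kernel $\zeta$. For $D\subset\{1,\dots,d-1\}$ put
\[
\varrho_D=(1-q_1)^n(1-q_2)^n\Sym\Biggl[\frac{t^{\chi-\sigma}\prod_{j\in D}(-q_1q_2t_{rj+1}/t_{rj})}{\prod_{i=1}^{n-1}(1-q_1q_2t_{i+1}/t_i)}\prod_{i<j}\zeta(t_i/t_j)\Biggr].
\]
By \cite[Section 2.7]{GN}, we have $\varrho_\varnothing=(1-q_1)[\cH_{m,n}]$ and $[\cH_{a,r}]=q_2^{r-1}[\cH'_{a,r}]$. Expanding the product in the formula of \cite[Section 2.8]{GN}, their generator becomes
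\begin{equation}\label{eq:Ebar}
\bar{\mathsf E}_{m,n}=\prod_{i=1}^d(1-q_1^i)^{-1}\sum_Dq_1^{\sum_{j\notin D}j}\varrho_D .
\end{equation}

\begin{thm}\label{thm:GN}
\begin{enumerate}
\item $\cH_{a,r}\cong\cH'_{a,r}\otimes q_2^{r-1}$.
\item There is an action of $S_d$ on $\cH_{a,r}^{\star d}$ whose antisymmetric part has class $\bar{\mathsf E}_{m,n}$.
\item The products of these antisymmetric parts with weakly increasing slopes generate $\Coh_{\cN,\T}(\cC_n)$ under cones and twists.
\end{enumerate}
\end{thm}
\begin{proof}
Let $\cE'_{m,n}$ be the cyclic permutation of $\cE_{m,n}$ in which $Z$ is the Hessenberg matrix. By \eqref{eq:koszul},
\begin{equation}\label{eq:H}
\cH_{m,n}=\Pi^{\binom{n-1}2}\otimes\cE'_{m,n}/y.
\end{equation}

(1) Both $\cE_{a,r}$ and $\cE'_{a,r}$ are exterior products with $\cO_{\C^3}$, so the module $\Ext(\cE_{a,r},\cE'_{a,r})$ is free. By the proof of Theorem \ref{thm:gen}, $\cE'_{a,r}$ is a sum of twists of $\cE_{a,r}$. It is indecomposable by Theorem \ref{thm:whit}(3) and cyclic symmetry. Hence $\cH_{a,r}$ is a twist of $\cH'_{a,r}$.

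By Proposition \ref{prop:hodge}, $\cH'_{a,r}$ is a sheaf. Where $Y$ is regular nilpotent, it preserves a unique flag and $\operatorname{ad}Y:\tn\to[\n,\n]$ is onto. So $\cH_{a,r}$ is a nonzero sheaf on that locus, and the cohomological shift is zero. The classes in $K$-theory determine the character.

(2) Twist $\cE$ so that $\cE/y=\cH_{a,r}$. Then $\cS=\cH_{a,r}^{\star d}$. We compute $\Ext(\cP,\cH_{m,n})$ using Lemma \ref{lem:adj} and the cyclic permutation of Lemma \ref{lem:rescox}, in which the twist is $\Pi^{d-1}$. For the parabolic $P$ of $\GL_r^d$ we have
\[
\tbinom{n-1}2+(d-1)=d\tbinom{r-1}2+\dim\n_P .
\]
So by \eqref{eq:H} all twists cancel, and
\[
\Ext(\cP,\cH_{m,n})=R/(x_i-x_j,\,y_i),
\]
with the generator in degree $0$. The group $S_d$ acts on the generator by a character. The same computation for $\GL_{2r}\times\GL_r^{d-2}$ shows that a transposition acts as it does for $d=2$. After multiplying all the actions by the sign if necessary, the character is trivial for all $d$.

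Next, $\Ext(\cP,\cS)$ is the quotient of $\sA$ by the $y_i$. By \eqref{eq:generic}, the action of $S_d$ on $\cS$ induces left multiplication on it. So $\Ext(\cP,\cS_\tau)=V_\tau\otimes R/(y_i)$. By the proof of Theorem \ref{thm:gen}(1), the class of an object $F$ is determined by the class of the module $\Ext(\cP,F)$. The Koszul complex on the $x_i-x_j$ now gives
\begin{equation}\label{eq:hooks}
[\cH_{m,n}]=\sum_{i=0}^{d-1}(-q_1)^i[\cS_{(d-i,1^i)}].
\end{equation}

By Theorem \ref{thm:ext}, $\varphi:s_\tau\mapsto[\cS_\tau]$ is a ring homomorphism on symmetric functions in an alphabet $\mathbf x$. Put $\mathbf x'=(1-q_1)\mathbf x$. Then \eqref{eq:hooks} says that $\varrho_\varnothing=\varphi(h_d[\mathbf x'])$.

Consider a shuffle product of two elements $\varrho$. In it, the factor $1-q_1q_2t_{i+1}/t_i$ at the junction is missing from the denominator. So the product is the sum of two elements $\varrho$, one with the junction in $D$ and one without. This is the recursion that determines the ribbon Schur functions $r_D$ from the $h_d$. Hence $\varrho_D=\varphi(r_D[\mathbf x'])$. Finally,
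\[
\sum_Dq_1^{\sum_{j\notin D}j}\,r_D[\mathbf x']=\prod_{i=1}^d(1-q_1^i)\cdot e_d\Bigl[\frac{\mathbf x'}{1-q_1}\Bigr],
\]
by the dual Cauchy identity and \cite[Proposition 7.19.11]{St}. Comparing with \eqref{eq:Ebar}, we get $\bar{\mathsf E}_{m,n}=\varphi(e_d)=[\cS_{(1^d)}]$.

(3) By Young's rule, the product of the antisymmetric parts attached to the columns of $\tau$ is the direct sum of $\cS_\tau$ and of objects $\cS_{\tau'}$ with $\tau'<\tau$. By induction on the dominance order, $\cS_\tau$ is an iterated cone of such products. Now apply Theorem \ref{thm:gen}(2).
\end{proof}

\section{Independence of the slope}\label{S:slope}

Let $\cA$ be the dg endomorphism algebra of $\cP$. By Theorem \ref{thm:gen}, $\sW_{m,n}$ is the category of $\T$-equivariant perfect $\cA$-modules. The cohomology of $\cA$ is $\sA$. Perfect modules over $\sA$, with zero differential, are the matrix factorizations of $0$ on $U/S_d$, where $U=(\C^3)^d$.

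\begin{thm}\label{thm:slope}
Up to $\T$-equivariant quasi-isomorphism, $\cA$ depends only on $d$. In particular, $\sW_{da,dr}\cong\sW_{0,d}$. For $d\le2$ the algebra $\cA$ is formal. For $d\ge3$ it is not even Morita equivalent to $\sA$.
\end{thm}

\subsection{Higher products}
Grade $\sA$ by the degrees in $x$, $y$ and $z$. All $A_\infty$-structures and morphisms below are $\T$-equivariant. Since $\sA$ is even, the only possible products are the $m_{2k+2}$, and the only possible components of morphisms are the $\phi_{2k+1}$. Both have degree $-(k,k,k)$.

Recall, for example from \cite{SW}, that $\HH^*(\sA,\sA)=\HH^*(R,\sA)^{S_d}$ and
\[
\HH^p(R,Rw)=\C[U^w]\otimes\Lambda^{p-l}U^w\otimes\det(U/U^w),\qquad l=\operatorname{codim}U^w.
\]
The total degree of $\HH^p$ is thus at least $-p$. So in degree $-(k,k,k)$, the group $\HH^{2k+2}$ vanishes for $k\ge3$, and $\HH^{2k+1}$ vanishes for $k\ge2$. In degree $-(1,1,1)$, the space $\HH^3(R,\sA)$ is spanned by constant trivectors and by one class $\psi_{ij}$ for each transposition. This class is the wedge of the three copies of the coroot. We have $w\psi_{ij}=\psi_{w(i)w(j)}$ and $\psi_{ji}=-\psi_{ij}$.

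The algebra $R$ acts strictly on $\cP$. So there is an $A_\infty$-morphism $\phi$ from $R$ to a minimal model of $\cA$. Its equation in arity $4$ says that $m_4|_R$ is a coboundary. Restriction to $R$ is injective on Hochschild cohomology, so we may assume that $m_4=0$. Then $\phi_3$ defines a class $\psi\in\HH^3(R,\sA)$, and the equation in arity $6$ reads
\begin{equation}\label{eq:m6}
[m_6]=\pm\,\psi\cup\psi.
\end{equation}
By the vanishing above, $[m_6]$ determines $\cA$. Constant trivectors are graded central and square to zero, so they do not contribute to \eqref{eq:m6}.

For $d\le2$ we get $[m_6]=0$, so $\cA$ is formal. For $d=2$, let $c=c_{a,r}$ be the coefficient of $\psi_{12}$ in $\psi$. It does not depend on the minimal model, because invariant classes do not involve $\psi_{12}$.

\begin{lem}\label{lem:psi}
For every $d$, we have $\psi=c\sum_{i<j}\psi_{ij}$ modulo constant trivectors.
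\end{lem}
\begin{proof}
Let $s_i$ be a simple reflection. By transitivity of induction, $R\to\cA$ factors through the dg algebra for the Levi subgroup in which blocks $i$ and $i+1$ are merged. That algebra is formal, with cohomology $R\rtimes\la s_i\ra$. The classes $[\phi_3]$ add under composition, and a class restricted from $R\rtimes\la s_i\ra$ is $s_i$-invariant. So $\psi-c\psi_{i,i+1}$ is $s_i$-invariant modulo constant trivectors. Thus the coefficient of $\psi_{i,i+1}$ is $c$, and $s_i$ preserves the coefficients of the other positive roots. Every positive root can be moved to a simple one by such steps.
\end{proof}

\subsection{The constant}
The next proof uses a deformation modeled on Lusztig's graded Hecke algebras \cite{Lu2}.

\begin{lem}\label{lem:c}
$c\ne0$.
\end{lem}
\begin{proof}
Take $d=2$ and work with traceless matrices. Now $U=\C^3$, its coordinates $x,y,z$ are the differences between the two blocks, and the transposition $s$ acts by $-1$. Put $A=\cE^0\boxtimes\cE^0$. For a factorization $N$ on $U$, Lemma \ref{lem:mackey} gives a functorial triangle
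\begin{equation}\label{eq:triangle}
A\boxtimes N\longrightarrow\Res\Ind(A\boxtimes N)\longrightarrow A\boxtimes s^*N.
\end{equation}
Suppose that $c=0$. The homotopy class of $\phi$ is determined by $\psi$, and $\HH^p(R,R)=0$ for $p>3$. So $\phi$ can be chosen with values in $R$. Then $R\oplus Rs$ is a decomposition of $\cA$ as an $A_\infty$-bimodule. This means that \eqref{eq:triangle} splits functorially.

Introduce a variable $t$ of the same degree as $z$, and replace $f$ by $f+t\tr XY$. The proofs of Lemmas \ref{lem:adj}--\ref{lem:mackey} and \ref{lem:rescox} work for this potential, and they allow extra parameters. The new potential vanishes on
\[
X\in H,\qquad Y\in\n,\qquad Z\in t\rho^\vee+\n,
\]
because there $[Y,Z]+tY\in[\n,\n]$. So the Coxeter objects deform. Let $A_t$ be the resulting deformation of $A$, and $\cE_t$ the deformed Coxeter object of rank $2r$. By the Nakayama lemma, $\Ext(A_t,A_t)=\C[t]$. On $U$ the potential is a nonzero multiple of $txy$.

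Apply the deformed triangle \eqref{eq:triangle} to the structure sheaf of the diagonal in $U\times U$, treating the second copy as parameters. The diagonal and the graph of $s$ are transversal. So the connecting morphism lies in a free $\C[t]$-module of rank one, and it has the degree of the generator. It vanishes at $t=0$, hence it is zero. Thus the deformed triangle also splits functorially.

Put $\cS_t=\Ind(A_t\boxtimes\cO/y)$. The splitting gives an element $e\in\Ext(\cS_t,\cS_t)$ of degree $0$ with $ez=-ze$. At $t=0$ it is a nonzero multiple of $s$, by Theorem \ref{thm:ext}. So $e$ is invertible.

On the other hand, the averages of $\rho^\vee$ over the two blocks differ by $r$. So, up to a twist, $\Res\cE_t=A_t\boxtimes\cO/(y,z-rt)$. Therefore
\[
\Ext(\cS_t,\cE_t)\cong\C[x,t]/(xt),
\]
with $z$ acting by $rt$. The invertible operator $e$ commutes with $t$ and anticommutes with $z$. Hence $t$ acts by zero on this module, which is false.
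\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:slope}]
By \eqref{eq:m6} and Lemma \ref{lem:psi}, $[m_6]=\pm c^2\Psi^2$, where $\Psi=\sum_{i<j}\psi_{ij}$. Rescaling the $z_i$ is an automorphism of $\sA$, and it multiplies $[m_6]$ by an arbitrary nonzero constant. By Lemma \ref{lem:c}, we may therefore assume that $[m_6]=\Psi^2$. This class depends only on $d$, which proves the first claim.

Let $d\ge3$. The quotient map $\sA\to\C S_d$ induces a ring homomorphism $\HH^*(R,\sA)\to\Lambda U\rtimes S_d$. Consider the coefficient of a $3$-cycle in the image of $\Psi^2$. It is a sum of three terms, one for each factorization of the cycle into two transpositions. Any two nonproportional coroots of $\SL_3$ form a basis of its coroot lattice. So up to sign the three terms are the same nonzero element of $\Lambda^6U$, and their sum is nonzero. Thus $[m_6]\ne0$.

It remains to exclude a Morita equivalence. For both $\cA$ and $\sA$, total Hochschild cohomology maps to the center $R^{S_d}$ of $\sA$. The map is onto, because traces of monomials in $X,Y,Z$ generate $R^{S_d}$. Its kernel is nilpotent, because $\HH^p(\sA,\sA)=0$ for $p>3d$. So in both cases $R^{S_d}$ is the quotient by the nilpotent elements.

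For $\sA$, the class $\partial=\sum z_i\partial_{z_i}$ acts on this quotient, through the bracket, as half the cohomological degree. A Morita equivalence would give a Hochschild cocycle $\partial_1+\partial_3+\dots$ of $\cA$ with the same property, where $\partial_p$ has arity $p$. The derivation $\partial_1$ of $\sA$ agrees with $\partial$ on the center. Since $\HH^1(\sA,\sA)$ consists of invariant vector fields, the two differ by an inner derivation. The cocycle equation in arity $6$ then says that $[\partial,m_6]=\pm2m_6$ is a coboundary. This contradicts $[m_6]\neq0$.
\end{proof}

\end{document}
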